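\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\tO}{\widetilde O}

\title{Sublinear bounds on the cop number when forbidding a subdivision as a minor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Andreae (1986) showed that forbidding a graph $H$ as a minor bounds the cop number by the number of edges of $H$. Kenter, Meger and Turcotte (2025) gained a constant factor when $H$ is heavily subdivided. We gain a power: if $H$ has $n$ edges and is a subdivision of a multigraph with $m$ edges, then connected $H$-minor-free graphs have cop number $O(m\log n)+\tO(n^{20/21})$. For an arbitrary $H$ with $n$ edges, we obtain the bound $\tO(D^{17/4}n^{3/4})$ for graphs of diameter $D$. Consequently, the cop number is polynomially sublinear in the circumference and in the vertex cover number, and it is subquadratic in $t$ for $K_t$-minor-free graphs of small diameter.
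\end{abstract}

\maketitle

\section{Introduction}

In the game of cops and robbers \cite{NW,Q,AF}, a team of cops and then a robber choose vertices of a connected graph $G$. The two sides move alternately, each piece either following an edge or staying still. The cops win if one of them ever shares a vertex with the robber. The least number of cops who can force a win is the \emph{cop number} $c(G)$.

Aigner and Fromme \cite{AF} showed that three cops suffice on planar graphs. Andreae \cite{A} extended their method to all proper minor-closed classes.

\begin{thm}[\cite{A}]
If $H-h$ has no isolated vertex for some $h\in V(H)$, then every connected $H$-minor-free graph $G$ satisfies $c(G)\le |E(H-h)|$.
\end{thm}

The best general bound so far is due to Kenter, Meger and Turcotte \cite{KMT}. They decompose $H-h$ into paths and cycles $P$ and prove that $c(G)\le 1+\sum_P\lceil \ell_P/3\rceil$, where $\ell_P$ differs from the length of $P$ by at most one. They also remove the additive $1$ in some cases. A long path thus costs a third of its length, and their bound is of order $|E(H)|$ for every decomposition.

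Sublinear bounds are known for two more restrictive parameters. Erde \cite{E} recently proved the weak Meyniel conjecture, showing that $c(G)=O(N^{3/4}\log N)$ for connected graphs on $N$ vertices; he reports that Geneson obtained essentially the same bound independently. Bose et al.\ \cite{B+} proved that $c(G)\le k/2^{(1-o(1))\sqrt{\log k}}$ if $G$ has vertex cover number $k$. Neither result applies to a class defined by a general forbidden minor. Even when $H$ is a path or a cycle, the known bounds are linear \cite{JKT,CM,KMT}.

Our main result lowers the cost of a long path to a logarithm. A \emph{thread} of $H$ is a path with at least one edge, or a rooted cycle, whose internal vertices have degree two in $H$. We write $\tO(f)$ for $O(f\log^C f)$, where $C$ is an absolute constant.

\begin{thm}\label{thm:main}
Let $H$ be a graph with $n\ge3$ edges and no isolated vertex, and let $\mathcal P$ be a set of threads partitioning $E(H)$. If $G$ is a connected $H$-minor-free graph, then
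\[
c(G)=O\Big(\sum_{P\in\mathcal P}\min\{|E(P)|,\log n\}\Big)+\tO\big(n^{20/21}\big).
\]
\end{thm}

This is always $O(n)$. It is smaller than the bound of \cite{KMT} by a power of $n$ whenever $|\mathcal P|\le n^{1-\varepsilon}$. Along the way we gain a power for \emph{every} $H$, provided that the diameter of $G$ is small.

\begin{thm}\label{thm:diam}
Let $H$ be a graph with $n\ge3$ edges and no isolated vertex. If $G$ is a connected $H$-minor-free graph of diameter at most $D\ge1$, then $c(G)=\tO(D^{17/4}n^{3/4})$.
\end{thm}

Neither bound depends on the order or the degrees of $G$. Here are some consequences.
\begin{itemize}
\item Graphs with no cycle longer than $\ell$ have cop number $\tO(\ell^{20/21})$.
\item Graphs with vertex cover number $k$ have cop number $\tO(k^{20/21})$.
\item $K_t$-minor-free graphs of polylogarithmic diameter have cop number $\tO(t^{3/2})$.
\end{itemize}
The results are asymptotic and say nothing new for small $H$. They also do not improve on \cite{KMT} when $H$ has few vertices of degree two and $G$ has large diameter.

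Section~\ref{sec:not} fixes notation. Section~\ref{sec:guard} contains the main new tool, a strategy for intercepting a robber who is heading for a given set of vertices. Both theorems are proved in Section~\ref{sec:main}, and the applications follow in Section~\ref{sec:app}.

\section{Notation}\label{sec:not}

Graphs are finite and simple, and logarithms are natural. For a vertex set $R$, we write $N(R)$ for the set of vertices outside $R$ with a neighbour in $R$. We call $R$ \emph{connected} if $G[R]$ is connected. The \emph{weak diameter} of $R$ is the largest distance in $G$ between two of its vertices.

A \emph{walk} of length $T$ is a sequence $u=(u_0,\dots,u_T)$ in which consecutive vertices are equal or adjacent, and $u_{\le i}=(u_0,\dots,u_i)$. A \emph{round} of the game is a move of the robber followed by a move of the cops. For real functions $f,g$ on a finite set, $\langle f,g\rangle=\sum_x f(x)g(x)$.

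A \emph{$W$-path} is a path with two distinct ends in $W$ and no other vertex in $W$. We use two known results about disjoint paths.

\begin{thm}[Chudnovsky et al.\ \cite{C+}]\label{thm:ears}
Let $W$ and $S$ be disjoint vertex sets of a graph and let $j\ge1$. Either there are $j$ disjoint $W$-paths each meeting $S$, or some set of at most $2j-2$ vertices meets every $W$-path that meets $S$.
\end{thm}

This is their theorem on non-zero paths in group-labelled graphs. Label each edge incident with $S$ by its own basis vector of a vector space over $\mathbb F_2$, and every other edge by $0$.

\begin{thm}[Bene\v s \cite{Be}; see \cite{L}]\label{thm:benes}
For every $N\ge2$ there is a graph with $O(N\log N)$ edges, no isolated vertex, and $N$ \emph{terminals}, in which any family of disjoint pairs of terminals can be joined by vertex-disjoint paths.
\end{thm}

Indeed, the Bene\v s network routes its inputs to its outputs along vertex-disjoint paths in any prescribed order. It suffices to add a perfect matching on the outputs.

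\section{Guarding paths and sets}\label{sec:guard}

Cops \emph{guard} a set if they capture the robber as soon as he enters it.

\begin{thm}[\cite{AF}]\label{thm:AF}
One cop can, after finitely many rounds, guard a given shortest path of a connected graph.
\end{thm}

When this is applied in a subgraph, the strategy remains valid as long as the robber stays in that subgraph.

The next lemma lets far fewer than $w$ cops defend $w$ vertices at a prescribed time. There is no restriction on the number of walks in $\Omega$.

\begin{lem}\label{lem:intercept}
Let $B\subseteq V(G)$ have weak diameter at most $D$. Let $D\ge1$, $w\ge2$ and $\kappa\ge\log w$ be integers, and put $T=\kappa D$. Let $\Omega$ be a set of walks of length $T$ in $G[B]$ with at most $w$ different last vertices. Then
\[
O\big(\kappa\, T^{5/2}w^{3/4}\log^5 w\big)
\]
cops have initial positions in $B$ and a strategy for $T$ rounds which captures the robber whenever his positions form a walk in $\Omega$.
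\end{lem}

\begin{proof}
Let $X$ be the set of last vertices, which we may assume is non-empty. If $w<T^6$, then $w<T^{3/2}w^{3/4}$ and we place a cop on each vertex of $X$. So assume that $w\ge T^6$, and set
\[
\theta=w^{-3/4}T^{-3/2},\qquad \eta=\frac1{Tw},\qquad \lambda=\log\frac2\eta,\qquad s=\lceil 8\lambda Tw\theta\rceil .
\]
Then $w\theta\ge1$ and $\lambda=O(\log w)$.

We use two kinds of cops, \emph{sentries} and \emph{followers}. Both rely on a probability distribution $\mu$ on $\Omega$ with full support. We first define the quantities that measure their success, and then choose $\mu$.

For $u\in\Omega$ and $0\le i\le T$, let $p_i^u(x)$ be the probability that a $\mu$-random walk ends at $x$, given that it begins with $u_{\le i}$. Let $p=p_{-1}^u$ be the unconditional law of the last vertex. If $v\sim\mu$, then $p_{-1}^v,p_0^v,\dots,p_T^v$ is a martingale. With the convention $0/0=0$, put
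\[
K_{i,j}(u,v)=\langle p_i^u,p_j^v\rangle,\qquad
a_i(u,x)=\E_{v\sim\mu}\,\frac{p_i^u(x)\,p_i^v(x)}{K_{i,i}(u,v)} .
\]
Both quantities lie in $[0,1]$.

A \emph{sketch} is a sequence $y\in X^s$. Let $h_y(x)$ be $\eta$ plus the proportion of the entries of $y$ that equal $x$. For $x\in X$, define
\[
\phi_j(y,x)=\E_{v\sim\mu}\big[\log\langle h_y,p_j^v\rangle \,\big|\, v_T=x\big].
\]
This lies in $[\log\eta,\log2]$, an interval of length $\lambda$. Let $\Phi_{i,j}(u,x)$ be the mean of $\phi_j(y,x)$ when the entries of $y$ are drawn independently from $p_i^u$. For $b\in\{0,D,\dots,T-D\}$, put
\begin{equation}\label{eq:score}
\Lambda_b(u)=\log p(u_T)+(\Phi_{b,b}-\Phi_{b,-1})+\sum_{i=b+D+1}^{T}(\Phi_{i,i}-\Phi_{i,i-1}),
\end{equation}
where every $\Phi$ is evaluated at $(u,u_T)$. There are at most $T$ bracketed differences, so $\Lambda_b(u)\le T\lambda$.

Let $\gamma=-\frac12\log w-3$. Call $u$ \emph{good} if $a_i(u,u_T)\ge\theta$ for some $0\le i\le T$, or $\Lambda_b(u)\ge\gamma$ for some $b$.

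\begin{claim}\label{cl:mu}
For some $\mu$ with full support, every walk in $\Omega$ is good.
\end{claim}

\begin{proof}
Suppose not. Let $\beta_\mu(u)$ be the positive part of the smallest of the numbers $\theta-a_i(u,u_T)$ and $\gamma-\Lambda_b(u)$. It vanishes exactly on the good walks. It is continuous on the distributions with full support, since the set of vanishing denominators does not depend on $\mu$.

Fix $0<\delta\le\theta$ with $w\delta(T\lambda-\gamma)<1/2$, and let $\mu_0$ be uniform on $\Omega$. Apply Brouwer's theorem to the map
\[
\mu\mapsto\delta\mu_0+(1-\delta)\frac{\beta_\mu}{\sum_u\beta_\mu(u)}
\]
on the simplex of distributions $\mu\ge\delta\mu_0$. We obtain a distribution $\mu$ under which the good walks have probability at most $\delta$.

Let $u,v$ be independent samples from $\mu$, and write $\E$ for expectation over both. They have the same last vertex with probability $\sigma=\langle p,p\rangle\ge1/w$. Let $\nu$ be their joint law conditioned on this event. Under $\nu$, every $K_{i,j}$ is positive, and $u$ is good with probability at most $w\delta$. Hence
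\begin{equation}\label{eq:upper}
\E_\nu\Lambda_b(u)<\gamma+\tfrac12\quad\text{for every }b.
\end{equation}
We derive a contradiction by bounding this mean from below.

If $F$ depends only on $u_{\le i}$ and $v_{\le j}$, then
\begin{equation}\label{eq:change}
\E_\nu F=\sigma^{-1}\E[K_{i,j}F].
\end{equation}
In particular, $\E_\nu[1/K_{i,j}]\le w$. Let $f_{i,j}=\E_\nu\log K_{i,j}$. Then $f_{i,j}=f_{j,i}$, $f_{T,T}=0$ and $f_{T,-1}=\E_\nu\log p(u_T)$. We claim that
\begin{equation}\label{eq:f}
f_{i,j}\ge-\log w,\qquad f_{T,-1}\ge f_{b,-1},\qquad
f_{i,i}-f_{i,i-1}\ge\tfrac12(f_{i,i}-f_{i-1,i-1}).
\end{equation}
All three follow from Jensen's inequality. The first uses $\E_\nu[1/K_{i,j}]\le w$, and the second uses $\E_\nu[K_{b,-1}/K_{T,-1}]\le\sigma^{-1}\E K_{b,-1}=1$. For the third, condition on $u_{\le i-1}$ and $v_{\le i-1}$ under the product law. Then $K_{i,i-1}$ and $K_{i-1,i}$ are independent, and each has mean $K_{i-1,i-1}$. So \eqref{eq:change} gives
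\[
\E_\nu\frac{K_{i,i-1}K_{i-1,i}}{K_{i,i}K_{i-1,i-1}}
\le\sigma^{-1}\E\frac{K_{i,i-1}K_{i-1,i}}{K_{i-1,i-1}}
=\sigma^{-1}\E K_{i-1,i-1}=1,
\]
whence $2f_{i,i-1}\le f_{i,i}+f_{i-1,i-1}$.

Next we compare $\Phi$ with $f$. Under $\nu$, given $u$, the walk $v$ has law $\mu$ conditioned on $v_T=u_T$. Thus
\[
\E_\nu\Phi_{i,j}(u,u_T)=\E_\nu\E_y\log\langle h_y,p_j^v\rangle,
\]
where $y$ is drawn from $p_i^u$. Since $\E_y\langle h_y,p_j^v\rangle=K_{i,j}+\eta$, concavity yields
\begin{equation}\label{eq:den}
\E_\nu\Phi_{i,j}\le f_{i,j}+\eta\,\E_\nu[1/K_{i,j}]\le f_{i,j}+1/T .
\end{equation}

For a lower bound when $j=i$, let $z=\langle h_y,p_i^v\rangle/(K_{i,i}+\eta)$. Then $z\ge\eta/2$. Given $u$ and $v$, it has mean $1$ and variance at most $V/s$, where
\[
V=K_{i,i}^{-2}\sum_x p_i^u(x)\,p_i^v(x)^2 .
\]
We have $\log z\ge(z-1)-4\lambda(z-1)^2$. Indeed, for $z\ge1/2$ this holds even with $1$ in place of $4\lambda$, and for $\eta/2\le z<1/2$ the right side is at most $-\lambda$. Therefore $\E_y\log z\ge-4\lambda V/s$. Using \eqref{eq:change} and then exchanging $u$ and $v$,
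\[
\E_\nu V=\sigma^{-1}\E\sum_x\frac{p_i^u(x)^2\,p_i^v(x)}{K_{i,i}}
=\sigma^{-1}\E\,a_i(u,u_T)\le w(\theta+\delta)\le2w\theta .
\]
By the choice of $s$,
\begin{equation}\label{eq:num}
\E_\nu\Phi_{i,i}\ge f_{i,i}-1/T .
\end{equation}

Finally, $f_{T,T}-f_{0,0}\le\log w\le\kappa$, so some $b$ satisfies $f_{b+D,b+D}\le f_{b,b}+1$. Substitute \eqref{eq:den} and \eqref{eq:num} into \eqref{eq:score}, and apply \eqref{eq:f}. The sum telescopes, giving
\[
\E_\nu\Lambda_b(u)\ge f_{b,b}-\tfrac12f_{b+D,b+D}-2
\ge\tfrac12f_{b,b}-\tfrac52\ge\gamma+\tfrac12 .
\]
This contradicts \eqref{eq:upper}.
\end{proof}

Fix $\mu$ as in Claim~\ref{cl:mu}.

\begin{claim}\label{cl:sentry}
For each $i$, there is a strategy for $\lceil16\theta^{-1}\log w\rceil$ sentries which captures the robber on every walk $u$ with $a_i(u,u_T)\ge\theta$.
\end{claim}

\begin{proof}
Place each sentry at $v_i$, for independent walks $v\sim\mu$. Call a non-empty set $A\subseteq X$ \emph{accessible} if a given sentry is within distance $T-i$ of $A$ with probability at least $\theta|A|$. By Chernoff's bound, an accessible set $A$ has fewer than $|A|$ sentries within that distance with probability at most $w^{-2|A|}$. These probabilities sum to at most $(1+w^{-2})^w-1<1$. Fix a placement in which this happens for no accessible set.

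After round $i$, the cops know $A_u=\{x:a_i(u,x)\ge\theta\}$. Every non-empty $A\subseteq A_u$ is accessible, because
\[
\theta|A|\le\sum_{x\in A}a_i(u,x)\le\Pr_{v\sim\mu}\big[p_i^v(x)>0\text{ for some }x\in A\big].
\]
By Hall's theorem, distinct sentries can occupy all vertices of $A_u$ by the end of round $T$.
\end{proof}

\begin{claim}\label{cl:follow}
For each $b$, there is a strategy for $O(T^{5/2}w^{3/4}\log^5w)$ followers which captures the robber on every walk $u$ with $\Lambda_b(u)\ge\gamma$.
\end{claim}

\begin{proof}
Let $s'=\lceil T^2\lambda^2\log(6w)\rceil$. By Hoeffding's inequality, each prefix $u_{\le i}$ has a list $L_i$ of $s'$ sketches such that
\[
\Big|\frac1{s'}\sum_{y\in L_i}\phi_j(y,x)-\Phi_{i,j}(u,x)\Big|\le\frac1T
\quad\text{for all }x\in X,\ j\in\{-1,i-1,i\}.
\]
Fix one such list for every prefix. The followers will use no information about the robber other than these lists.

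A follower starts anywhere in $B$ and builds a random walk $v\in\Omega$. After round $b$, he picks $y$ uniformly from $L_b$ and chooses $v_{\le b+D}$ with probability
\[
\mu(v_{\le b+D})\,\frac{\langle h_y,p_b^v\rangle}{\langle h_y,p\rangle}.
\]
He spends the next $D$ rounds travelling to $v_{b+D}$. In each round $i>b+D$, he picks $y$ uniformly from $L_i$ and moves to a vertex $v_i$ chosen with probability
\[
\mu(v_i\mid v_{\le i-1})\,\frac{\langle h_y,p_i^v\rangle}{\langle h_y,p_{i-1}^v\rangle}.
\]
These are probability distributions by the martingale property.

For fixed lists, the probability of producing $v$ is $\mu(v)$ times the product of the above ratios, each averaged over its list. Sum this over all $v$ ending at $u_T$. Then apply Jensen's inequality, first to the conditional law of $v$ and then to each average. We find that the follower ends at $u_T$ with probability at least
\[
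\exp(\Lambda_b(u)-2)\ge e^{-5}w^{-1/2}.
\]

His random choices can be made in advance for all possible histories of lists, which gives a deterministic strategy. Whether it ends at $u_T$ depends only on $(L_0,\dots,L_T,u_T)$. This tuple takes at most $w^{ss'(T+1)+1}$ values. By the union bound, among
\[
\big\lceil e^5\sqrt w\,(ss'(T+1)+2)\log w\big\rceil=O\big(T^4w^{3/2}\theta\log^5w\big)
\]
independent followers there is, with positive probability, a successful one for every relevant tuple. Substituting the value of $\theta$ gives the stated number.
\end{proof}

Use a team of sentries for each of the $T+1$ values of $i$, and a team of followers for each of the $\kappa$ values of $b$. Every walk is good, so the lemma follows.
\end{proof}

\section{Main result}\label{sec:main}

As in \cite{A,KMT}, the cops shrink the robber's territory while building a minor along its boundary. We use the variant in which each branch set is a union of shortest paths from one vertex \cite{A+}. The proof has three steps.
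\begin{itemize}
\item We describe the states of the game and how to extend them.
\item In a region of small weak diameter, we guard the boundary using Lemma~\ref{lem:intercept}. This proves Theorem~\ref{thm:diam}.
\item In general, we build a smaller pattern in place of $H$. Either many long paths complete it to $H$, or the cops make progress using the second step.
\end{itemize}

\begin{definition}\label{def:state}
Let $F$ be a graph with no isolated vertex and let $G_0$ be a connected graph. A \emph{state} for $F$ in $G_0$ consists of a \emph{territory} $R$ containing the robber, a set $I\subseteq V(F)$, and \emph{bags} $A_v$ for $v\in I$, such that:
\begin{enumerate}
\item $R$ and the bags are pairwise disjoint connected sets, and $A_u$ is adjacent to $A_v$ whenever $uv\in E(F[I])$;
\item every bag is adjacent to $R$;
\item $A_v$ contains at most $\deg_F(v)$ distinguished paths, its \emph{spokes}, each of which is a shortest path in $G_0[R_0]$ for some $R_0\supseteq R$;
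\item every vertex of $N(R)$ lies on a spoke.
\end{enumerate}
\end{definition}

Initially $R=V(G_0)$ and $I=\emptyset$. A state has at most $2|E(F)|$ spokes. If $I=V(F)$, then $F$ is a minor of $G_0$.

Otherwise the state can be \emph{extended}. Choose $v\notin I$ and $r\in R$. For each neighbour $u\in I$ of $v$, take a shortest path in $G_0[R]$ from $r$ to a vertex adjacent to $A_u$. If there is no such $u$, take the one-vertex path $r$. These paths are the spokes of a new bag $A_v$, which is their union. Once the robber is kept out of $A_v$, replace $R$ by his component of $G_0[R\setminus A_v]$ and discard all bags not adjacent to it. The result is a state with a smaller territory.

\subsection{Regions of small diameter}

Theorem~\ref{thm:diam} is the case $B=V(G)$ of the following statement.

\begin{prop}\label{prop:ball}
Let $H$ have $n\ge3$ edges and no isolated vertex. Let $G$ be connected and $H$-minor-free, and let $B\subseteq V(G)$ be connected with weak diameter at most $D\ge1$. Then $\tO(D^{17/4}n^{3/4})$ cops, starting anywhere in $G$, can capture a robber who moves only in $G[B]$.
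\end{prop}

\begin{proof}
Choose an integer $\kappa=O(\log(nD))$ such that $\kappa\ge\log w$, where $T=\kappa D$ and $w=2n(6T+1)$. We use $3T$ teams of the size given by Lemma~\ref{lem:intercept}. In total this is $\tO(D^{7/2}w^{3/4})=\tO(D^{17/4}n^{3/4})$ cops. They first move to $B$.

We maintain a state for $H$ in $G[B]$. It can always be extended, since $G$ is $H$-minor-free. Play is divided into phases of $3T$ rounds. At the start of a phase we choose the new bag $A_v\subseteq R$, and at its end we complete the extension.

The teams work in rotation, one starting a shift of $3T$ rounds before each round. Suppose a shift starts with the robber at $r\in R$. Let $X$ consist of the vertices on current spokes, including those of $A_v$, that can be reached from $r$ by a walk of length at most $3T$ with all vertices except possibly the last in $R$. By Definition~\ref{def:state}(3), two vertices of $X$ on one spoke are at distance at most $6T$ along it. Hence $|X|\le w$.

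Let $\Omega$ be the set of all walks of length $T$ in $G[B]$ ending in $X$. The team spends $2T$ rounds reaching the initial positions of Lemma~\ref{lem:intercept}, and then plays its strategy for $T$ rounds. There is time for this, because the team finished its previous shift within distance $T$ of $B$, and $D\le T$. Thus the robber is captured if he is in $X$ at the end of the shift.

Suppose that the robber leaves the current territory $R$ for the first time in some round. This cannot occur in the first phase. The team whose shift ends in that round was given a territory containing $R$ and spokes covering $N(R)$. The robber has stayed in that territory until now, so he is in the team's set $X$ and is captured. Similarly, the first team of a phase captures him if he is in $A_v$ when the phase ends.

Thus every phase ends with a capture or with a smaller territory, and the cops win.
\end{proof}

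\subsection{Proof of Theorem~\ref{thm:main}}

Let $\mathcal L$ be the set of threads in $\mathcal P$ with more than $\log n$ edges. Let $H_0$ be obtained from $H$ by deleting their edges and internal vertices. Set
\[
D=\lceil n^{1/21}\rceil,\qquad
k=1+\sum_{P\in\mathcal L}\Big\lceil\frac{|E(P)|}{D}\Big\rceil\le1+|\mathcal L|+n^{20/21}.
\]

Let $\Gamma$ be given by Theorem~\ref{thm:benes} with $2|\mathcal L|+8k$ terminals. Form $F$ from the disjoint union of $H_0$ and $\Gamma$ as follows. For each $P\in\mathcal L$, join each of its two ends to a terminal used for no other purpose; the root of a cycle counts as both ends. Call the other $8k$ terminals \emph{ports}. Then $F$ has no isolated vertex, and
\[
|E(F)|=O\big(|E(H_0)|+|\mathcal L|\log n+n^{20/21}\log n\big).
\]

We maintain a state for $F$ in $G$, with one modification. The bag of each port in $I$ has a distinguished vertex, its \emph{tip}. Condition (4) is relaxed to say that every vertex of $N(R)$ lies on a spoke or is a tip. When the bag of a port is created, any of its vertices is chosen as the tip.

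Each spoke is guarded by its own cop using Theorem~\ref{thm:AF}, and each tip is occupied by its own cop. This confines the robber to $R$. We also have $16k$ spare cops, and a squad large enough for Proposition~\ref{prop:ball} with weak diameter $4D$. The squad has $\tO(n^{17/84+3/4})=\tO(n^{20/21})$ members, so the total number of cops is within the claimed bound.

Say that the cops \emph{make progress} if they capture the robber or reach a state with a smaller territory. It suffices to show that they can always do so. If $I\ne V(F)$, they extend the state.

Assume from now on that $I=V(F)$ and, for a contradiction, that the cops cannot make progress. If a tip is not adjacent to $R$, move it and its cop to a vertex of the same bag that is adjacent to $R$. An \emph{ear} is a path between two distinct tips whose interior is non-empty and contained in $R$.

\begin{claim}\label{cl:ears}
Let $1\le j\le4k$, let $W$ be a set of at least $2j$ tips, and let $U$ be empty or have weak diameter at most $4D$. Then there are $j$ disjoint ears with ends in $W$, each having an internal vertex outside $U$.
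\end{claim}

\begin{proof}
Suppose not. Let $G'$ be $G[R\cup W]$ with the edges inside $W$ deleted. By Theorem~\ref{thm:ears}, a set $Y$ of at most $2j-2$ vertices meets every $W$-path of $G'$ that meets $R\setminus U$. Spare cops occupy $Y$, confining the robber to a component $R_1$ of $G[R\setminus Y]$. Let $W_1$ be the set of vertices of $W\setminus Y$ adjacent to $R_1$.

We first confine the robber to a connected set $R_2\subseteq R_1$ with $|N_{G'}(R_2)|\le2j-1$. If $|W_1|\le1$, take $R_2=R_1$.

Otherwise, let $B$ be the set of vertices of $R_1$ that lie on a $W_1$-path of $G'[R_1\cup W_1]$. Then $\emptyset\ne B\subseteq U$. Add to $G'[R_1\cup W_1]$ a new vertex $a$ adjacent to all of $W_1$. Any two vertices of $W_1$ are joined through $R_1$, so all edges at $a$ lie in one block. The vertex set of this block is $B\cup W_1\cup\{a\}$. Hence every component of $G[R_1\setminus B]$ has exactly one neighbour in $B\cup W_1$. This neighbour is in $B$, because $R_1$ is connected. It follows that $B$ is connected.

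Define the robber's \emph{shadow} to be his position if that is in $B$, and otherwise the neighbour in $B$ of his component of $G[R_1\setminus B]$. The shadow moves like a robber in $G[B]$. By Proposition~\ref{prop:ball}, the squad catches it at some vertex $x$, where we leave a cop. The robber is then captured or confined to a component $R_2$ of $G[R_1\setminus B]$ with $N_{G'}(R_2)\subseteq Y\cup\{x\}$, as required.

Now let $Z$ be a smallest set meeting all paths from $W$ to $N_{G'}(R_2)$ in $G'-R_2$. Then $|Z|\le2j-1<|W|$. By Menger's theorem, there are $|Z|$ disjoint such paths, each meeting $W$ only in its first vertex and meeting $Z$ exactly once. Truncate each of them at its vertex in $Z$.

Let $R'$ be the component of $G[R\setminus Z]$ containing $R_2$. No path of $G'-Z$ joins $W$ to $R'$. Therefore $R'$ avoids the truncated paths. Moreover, among their vertices and the vertices of $W$, only those in $Z$ can be adjacent to $R'$.

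Spare cops occupy $Z$. Add each truncated path to the bag containing its first vertex, and declare its last vertex to be the new tip. The cop on the old tip becomes a spare cop. Release the cops placed on $Y$ and the squad, and discard the bags not adjacent to $R'$. This is a state with territory $R'$. A tip in $W\setminus Z$ was adjacent to $R$ but is not adjacent to $R'$, so $R'\subsetneq R$. The cops have made progress, a contradiction.
\end{proof}

A \emph{link} is an ear, or a pair of disjoint ears, containing two vertices at distance at least $D$ in $G$.

\begin{claim}\label{cl:links}
There are $k$ pairwise disjoint links.
\end{claim}

\begin{proof}
Apply Claim~\ref{cl:ears} to all $8k$ tips, with $j=4k$ and $U=\emptyset$, to obtain $4k$ disjoint ears. Choose a maximal family of disjoint pairs of these ears that form links. We may assume that there are fewer than $k$ pairs. Then at least $2k+2$ ears remain, no two of which form a link.

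Let $t$ be an end of one remaining ear, and let $W$ be the set of ends of the others. Then $|W|\ge4k$, and every vertex of $W$ is within distance $D$ of $t$. Apply Claim~\ref{cl:ears} to $W$, with $j=k$ and with $U$ the ball of radius $2D$ about $t$. Each of the resulting ears is a link.
\end{proof}

\begin{claim}\label{cl:minor}
$H$ is a minor of $G$.
\end{claim}

\begin{proof}
Give each $P\in\mathcal L$ its own $\lceil|E(P)|/D\rceil$ links. List their ears as $E_1,\dots,E_r$, keeping ears of the same link consecutive, and orient each ear. Form the following pairs of terminals:
\begin{itemize}
\item the terminal of the first end of $P$ with the port at the start of $E_1$;
\item for $1\le i<r$, the port at the end of $E_i$ with the port at the start of $E_{i+1}$;
\item the port at the end of $E_r$ with the terminal of the second end of $P$.
\end{itemize}
Over all $P\in\mathcal L$ these pairs are disjoint, so they can be joined by disjoint paths of $\Gamma$. The bags along each such path have a connected union. These unions are disjoint from each other, from $R$, and from the bags of $H_0$.

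Contract each bag of $H_0$ to a vertex. For each $P\in\mathcal L$ we now obtain a path or rooted cycle $Q_P$ with the same ends as $P$, which traverses $E_1,\dots,E_r$ in order. The interiors of the $Q_P$ are pairwise disjoint and avoid the contracted vertices. Each link accounts for at least $D$ edges of $Q_P$, so $|E(Q_P)|\ge|E(P)|$. Contracting the surplus edges gives a copy of $H$.
\end{proof}

Claim~\ref{cl:minor} contradicts the hypothesis on $G$, and Theorem~\ref{thm:main} follows. \qed

\subsection{Key ideas of the proof}

We indicate which ingredients come from earlier work.
\begin{enumerate}
\item Playing one cop against a random walk, averaging over his starting time, and then taking a union bound are ideas of Erde \cite{E}. His bound is $O(D\sqrt N\log N\log(\Delta+1))$ for graphs of order $N$, diameter $D$ and maximum degree $\Delta$. His cop walks backwards along the predicted route and may meet the robber anywhere. Our followers walk forwards and meet him in the prescribed set $X$. Their analysis rests on the symmetry between $u$ and $v$.
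\item A union bound over all walks would introduce the factor $\log\Delta$, which cannot be bounded in terms of $H$. We avoid it by letting the followers see only sketches, in the spirit of the sparse strategies of Lipton and Young \cite{LY}. The central point is the computation of $\E_\nu V$: sketches can be inaccurate only when sentries are effective. The fixed point makes a single distribution serve for all walks.
\item The sentries adapt the use of random cops and Hall's theorem in \cite{LP,SS}. Teams working in shifts appear in \cite{B+}.
\item In \cite{KMT}, a long path of $H$ is represented by a guarded path. Here the long paths are found only in the final contradiction, so they never need to be guarded.
\end{enumerate}

\section{Applications}\label{sec:app}

\subsection{Subdivisions}

The following simpler form of Theorem~\ref{thm:main} uses one thread for each edge of the multigraph.

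\begin{cor}\label{cor:sub}
Let $H$ have $n\ge3$ edges and be a subdivision of a multigraph with $m$ edges and no isolated vertex. Then every connected $H$-minor-free graph has cop number $O(m\log n)+\tO(n^{20/21})$.
\end{cor}

For example, if $H$ is $K_t$ with every edge replaced by a path of length $\ell$, the bound is $O(t^2\log(t\ell))+\tO((t^2\ell)^{20/21})$. The bound of \cite{KMT} is of order $t^2\ell$.

\subsection{Long cycles and vertex covers}

\begin{cor}
Let $G$ be connected and let $\ell\ge2$. If $G$ has no cycle longer than $\ell$, then $c(G)=\tO(\ell^{20/21})$. In particular, this holds if $G$ has no path longer than $\ell-1$, or has a vertex cover of size at most $\ell/2$.
\end{cor}

\begin{proof}
Apply Corollary~\ref{cor:sub} to the cycle of length $\ell+1$, with $m=1$. Each of the other two hypotheses excludes cycles longer than $\ell$.
\end{proof}

This improves the linear bounds of \cite{JKT,CM,KMT} for cycles and paths, and the bound of \cite{B+} for vertex covers.

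\subsection{Complete graphs, wheels and complete bipartite graphs}

\begin{cor}
Let $G$ be connected with diameter at most $D\ge1$, and let $t\ge3$. If $G$ is $K_t$-minor-free, then $c(G)=\tO(D^{17/4}t^{3/2})$. If $G$ excludes $K_{2,t}$, $K_{3,t}$ or the wheel with $t$ spokes as a minor, then $c(G)=\tO(D^{17/4}t^{3/4})$.
\end{cor}

\begin{proof}
Count the edges of the forbidden graph and apply Theorem~\ref{thm:diam}.
\end{proof}

The first bound is subquadratic for $D\le t^{2/17-\varepsilon}$. In this range it gives the improvement sought by Bollob\'as, Kun and Leader \cite{BKL}. The second is sublinear for $D\le t^{1/17-\varepsilon}$.

\section{Future directions}

The main remaining question is whether the diameter can be removed from Theorem~\ref{thm:diam}. We do not know this even for wheels. Our argument needs long paths of $G$ to be useful in building $H$, and a long path with few neighbours does not help to build a wheel.

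We do not expect the exponent $20/21$ to be optimal. Every graph with fewer vertices than $H$ is $H$-minor-free, so incidence graphs of projective planes give the lower bound $\Omega(\sqrt{|V(H)|})$. A matching upper bound when $H$ is a cycle would imply Meyniel's conjecture.

\end{document}
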